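# Self-avoiding polygons on the square lattice: the exponent 5/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p_n$ be the number of self-avoiding polygons of length $n$ in $\mathbb Z^2$ up to translation, and let $\mu$ be the connective constant. We prove that $\sum_{m\ge n}p_m\mu^{-m}\le n^{-2/3+o(1)}$. Hence $p_n\mu^{-n}\le n^{-5/3+o(1)}$ on a set of even integers of density one, which improves Hammond's exponent $3/2$. We also obtain $p_n\mu^{-n}\le n^{-7/6+o(1)}$ for all $n$, which improves Madras's exponent $1/2$. The main tool is a new non-intersection estimate for two independent infinite bridges.

## 1. Introduction

It is predicted that $p_n\mu^{-n}=n^{-5/2+o(1)}$ for even $n$. To my knowledge, the best previous upper bounds on $\mathbb Z^2$ are the following.

- Madras [9] proved that $p_n\mu^{-n}\le Cn^{-1/2}$ for all $n$.
- Hammond [5, Theorem 1.3] proved that, for each $\delta>0$, the bound $p_n\mu^{-n}\le n^{-3/2+\delta}$ holds on a set of even $n$ of density one.

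A related quantity is the *closing probability*: the probability that a uniform $n$-step self-avoiding walk ends next to its starting point. Improving on [3], Hammond bounded it by $n^{-1/2+o(1)}$ for all $n$ [6], and by $n^{-4/7+o(1)}$ on a set of odd $n$ of upper density at least $1/1250$ [7]. He obtained $n^{-2/3+o(1)}$ assuming that two critical exponents exist [7].

For recent work on the counting and displacement of open walks, see [1, 2]. I have not seen the full text of [2], and neither paper is used here.

The *width* and *height* of a polygon are the side lengths of its bounding box, and its *diameter* is the larger of the two. Sums over polygons are always taken up to translation.

**Theorem 1.** For every $\varepsilon>0$ and all $L,n\ge1$,
$$\sum_{\Pi:\ \operatorname{diam}\Pi\ge L}\mu^{-|\Pi|}\le C_\varepsilon L^{-4/3+\varepsilon},\qquad \sum_{m\ge n}p_m\mu^{-m}\le C_\varepsilon n^{-2/3+\varepsilon}.$$

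**Theorem 2.** Let $0<\varepsilon<\delta<1$.

(a) The bound $p_n\mu^{-n}\le n^{-5/3+\delta}$ holds for all but $O(N^{1-\delta+\varepsilon})$ of the even integers $n\le N$.

(b) For every $n\ge1$, $p_n\mu^{-n}\le C_\varepsilon n^{-7/6+\varepsilon}$.

(c) The closing probability is at most $n^{-2/3+\delta}$ on a set of odd $n$ of density one.

**Outline.** Let $M$ be the critical weight of the polygons of diameter about $L$. We join three such polygons, using the middle one as a connector, so that the outer two have of order $L^2$ relative positions. The resulting polygons have total weight about $L^2M^3$.

Each of them splits into two bridges with the same displacement. That displacement is spread over $L^2$ values, so the coincidence costs a factor $L^{-2}$. The two bridges must also avoid each other near both ends. Theorem 3 below shows that this second cost cancels the total weight of all pairs of bridges, up to a factor $L^{o(1)}$. Thus $L^2M^3\le L^{-2+o(1)}$.

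Polygon joining is due to Madras [9]. Lemma 4 adapts Hammond's bound on global join plaquettes [5], and the zigzags of Section 3 are related to those of Duminil-Copin and Hammond [4]. The substantial results that we quote are Kesten's bridge identity and, for Theorem 2(b) only, his pattern theorem [8].

Constants $c,C>0$ are absolute and may change from line to line.

## 2. Bridges

The *weight* of a self-avoiding path or polygon with $n$ vertices is $w=\mu^{-n}$. The weight of a family is the sum of the weights of its members. *Column* $k$ is the set of vertices with $x=k$.

A *bridge* is a self-avoiding path $\omega=(\omega_1,\dots,\omega_n)$, up to translation, such that $x(\omega_1)\le x(\omega_k)\le x(\omega_n)$ for all $k$. Prepending a horizontal edge gives an $n$-step bridge in the usual sense. The *displacement* of $\omega$ is $V(\omega)=\omega_n-\omega_1+e_1$. Its first coordinate $X(\omega)$ is the *span*. We also allow the empty bridge, with weight $1$ and displacement $0$.

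Bridges are concatenated by inserting one rightward edge between them, so displacements add and weights multiply. The *mirror image* $\omega^*$ is obtained by reflecting $\omega$ in a vertical line and reversing its direction.

Place $\omega$ in columns $1,\dots,X$. An integer $s$ is a *level* of $\omega$ if $s\in\{0,X\}$ or if $\omega$ crosses the line $x=s+\frac12$ exactly once. Cutting at the levels gives the unique factorization of $\omega$ into irreducible bridges, which we call its *pieces*.

**Kesten's identity** ([8]; see [10, §4.2]). The irreducible bridges have total weight $1$.

Thus $w$ is a probability measure on pieces. It is invariant under $*$ and under reflection in a horizontal line. A *strand* is an infinite i.i.d. sequence of pieces, identified with its concatenation. We say that a strand *begins with* $\omega$ if $\omega$ is the concatenation of its first few pieces. This event has probability $w(\omega)$.

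Let $0=S_0<S_1<\cdots$ be the levels of a strand. For integers $L\ge1$, put
$$U(L)=\sum_{i\ge0}\mathbb P(S_i<L).$$
This is the weight of the bridges of span less than $L$. It is also the mean of the first index $\tau$ with $S_\tau\ge L$. Clearly $1\le U(L)\le L$.

We often use the *restart property*: given a strand up to a stopping index $\tau$, the expected number of its levels in $[S_\tau,S_\tau+L)$ is $U(L)$. For integers $k\ge1$, we have
$$U(kL)\le kU(L),\qquad U(L)\,\mathbb E\min(1,S_1/L)\le2. \tag{1}$$
The first inequality follows from the restart property. The second is Wald's identity, since the spans truncated at $L$ sum to at most $2L$ up to the first level $\ge L$.

Extend a bridge by a horizontal half-edge at each end. It then divides the strip $\frac12\le x\le X+\frac12$ into the points *above* it and the points *below* it. If $s$ is a level, the points of the line $x=s+\frac12$ above the bridge are exactly those higher than the unique crossing. Therefore, whether a vertex is above, on or below a bridge depends only on the placed piece that occupies its column. This extends the three notions to infinite concatenations.

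## 3. Two strands

Let $\alpha$ and $\beta$ be independent strands, started at $(1,1)$ and $(1,0)$, with levels $(S_i)$ and $(T_j)$. Let $E_L$ be the event that, in columns $1,\dots,L$, every vertex of $\alpha$ is above $\beta$ and every vertex of $\beta$ is below $\alpha$.

The event $E_0$ is certain, and $E_L$ decreases with $L$. It is determined by the two strands up to their first levels $\ge L$. Define
$$A(L)=\sum_{i\ge0}\mathbb P(S_i<L,\ E_{S_i})=\sum_{j\ge0}\mathbb P(T_j<L,\ E_{T_j}).$$
The two sums agree by reflection in the line $y=\frac12$.

**Theorem 3.** For every $\varepsilon>0$, $A(L)\le C_\varepsilon L^\varepsilon$.

We shall prove that, for powers of two $4\le K\le H\le L$,
$$A(2L)\le A(L)+C(\log K)A(L/K)+2KA(L/H)+4K\sqrt H. \tag{2}$$

To deduce the theorem, put $\eta=(2^\varepsilon-1)/2$. Choose $K$, and then $H$, so that
$$C(\log K)K^{-\varepsilon}+2KH^{-\varepsilon}\le\eta.$$
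Choose $D\ge4K\sqrt H/\eta$ such that $A(L)\le DL^\varepsilon$ for $L\le H$. By (2) and induction, this bound holds for all powers of two. Since $A$ is increasing, the theorem follows.

### Setup for the proof of (2)

Put $r=L/K$, $r'=L/H$ and $u=U(r)$, so that $U(L)\le Ku$. Let $F$ be the set of pairs $(\alpha,\beta)$ such that:

1. $E_L$ holds;
2. $\beta$ has a level in $[L,2L)$;
3. no piece of $\beta$ of span at least $r$ begins at a level less than $r'$.

Put $a=\mathbb P(F)$. By the restart property, $A(2L)-A(L)$ is at most $U(L)$ times the probability of conditions 1 and 2. The probability that condition 1 holds and condition 3 fails is at most
$$\sum_j\mathbb P(T_j<r',\ E_{T_j})\,\mathbb P(S_1\ge r)\le 2A(r')/u,$$
by (1). Hence
$$A(2L)-A(L)\le U(L)a+2KA(r').$$
It remains to prove
$$U(L)a\le C(\log K)A(r)+4K\sqrt H. \tag{3}$$
We may assume that $a>0$.

Define $f(\alpha)=\mathbb P(F\mid\alpha)$ and $g(\beta)=\mathbb P(F\mid\beta)$, regarded as functions of sequences of pieces. Let $\theta$ delete the first piece of a sequence. Set
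$$\Phi(\alpha)=\sum_{i:\,S_i<r}f(\theta^i\alpha),\qquad \Psi(\beta)=\sum_{j:\,T_j<r}g(\theta^j\beta).$$
Both have mean $ua$. Finally, put
$$\lambda=ua/4,\qquad \pi_1=\mathbb P(\Phi\ge\lambda),\qquad\pi_2=\mathbb P(\Psi\ge\lambda).$$
We will bound $\pi_1\pi_2$ from below and from above.

### Step 1. A lower bound

We claim that
$$\pi_1\pi_2\ge\frac{ua}{1024\,A(r)}. \tag{4}$$

For nonnegative random variables $Y_{ij}$, write
$$\langle Y\rangle=\mathbb E\sum_{i,j:\ S_i<r,\ T_j<r}\mathbf 1_F(\theta^i\alpha,\theta^j\beta)\,Y_{ij}.$$
If $Y$ depends only on $i$ and $\alpha$, then
$$\langle Y\rangle=u\,\mathbb E\sum_{i:\,S_i<r}f(\theta^i\alpha)Y_i.$$
The analogous formula holds for $\beta$. Thus $\langle1\rangle=u^2a$, and each of $\langle\mathbf 1_{\Phi<\lambda}\rangle$ and $\langle\mathbf 1_{\Psi<\lambda}\rangle$ is at most $u\lambda$. Therefore
$$\langle\mathbf 1_{\Phi\ge\lambda}\mathbf 1_{\Psi\ge\lambda}\rangle\ge u^2a/2. \tag{5}$$

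Let $\Phi_i$ be the part of the sum defining $\Phi$ with indices at least $i$, and define $\Psi_j$ likewise. These are positive almost everywhere for the measure $\langle\cdot\rangle$. The inequality
$$\frac{\Phi_i-\Phi_{i+1}}{\sqrt{\Phi_i}}\le2\big(\sqrt{\Phi_i}-\sqrt{\Phi_{i+1}}\big)$$
telescopes. Together with Cauchy–Schwarz, it gives
$$\langle\Phi_i^{-1/2}\mathbf 1_{\Phi\ge\lambda}\rangle\le2u\,\mathbb E\big[\sqrt\Phi\,\mathbf 1_{\Phi\ge\lambda}\big]\le2u\sqrt{ua\pi_1}. \tag{6}$$
The same bound holds for $\Psi$, with $\pi_2$ in place of $\pi_1$.

Next, expand $\langle\Phi_i\Psi_j\rangle$ as a sum over $i\le i'$ and $j\le j'$. If $(\theta^i\alpha,\theta^j\beta)\in F$, then this pair satisfies $E_s$ for $s=\min(S_{i'}-S_i,\,T_{j'}-T_j)$. That condition involves only pieces $i+1,\dots,i'$ of $\alpha$ and pieces $j+1,\dots,j'$ of $\beta$. It is independent of the earlier pieces and of $f(\theta^{i'}\alpha)g(\theta^{j'}\beta)$. Consequently
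$$\langle\Phi_i\Psi_j\rangle\le u^2a^2\sum_{k,l\ge0}\mathbb P\big(S_k<r,\ T_l<r,\ E_{\min(S_k,T_l)}\big)\le2u^3a^2A(r). \tag{7}$$
For the last inequality, consider the terms with $S_k\le T_l$ and restart $\beta$ at its first level $\ge S_k$. These terms sum to at most $uA(r)$. The remaining terms are treated symmetrically.

Apply Hölder's inequality to the identity
$$1=(\Phi_i\Psi_j)^{1/5}(\Phi_i^{-1/2})^{2/5}(\Psi_j^{-1/2})^{2/5}.$$
By (5)–(7),
$$(u^2a/2)^5\le 2u^3a^2A(r)\cdot4u^3a\pi_1\cdot4u^3a\pi_2.$$
This is (4).

### Step 2. Counting zigzags

Let $\gamma=(\gamma_k)_{k\in\mathbb Z}$ be a two-sided i.i.d. sequence of pieces. Its levels are given by $G_0=0$ and $G_k-G_{k-1}=X(\gamma_k)$. For each $t$, the sequences
$$\gamma_t^+=(\gamma_{t+1},\gamma_{t+2},\dots),\qquad\gamma_t^-=(\gamma_t^*,\gamma_{t-1}^*,\dots)$$
are independent strands. Put
$$\sigma=\mathbb E\sum_{j:\ r\le G_j<L}g(\gamma_0^+)f(\gamma_j^-).$$
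We claim that
$$U(L)\,\sigma\le2\mu^4H. \tag{8}$$

For nonempty bridges $b,m,d$, let $Z(b,m,d)$ be the following walk. Follow $b^*$; step right, up and left; follow $m$ backwards; step left, up and right; follow $d$. Each of the two turns adds two vertices.

Call $(b,m,d)$ *admissible* if:

- $L\le X(b)<3L$, and $b$ satisfies condition 3 in the definition of $F$;
- $r\le X(m)<L$;
- $X(d)$ is the first level of $d$ that is at least $L$;
- $Z(b,m,d)$ is self-avoiding.

In this case $Z(b,m,d)$ is a bridge, because both $X(b)$ and $X(d)$ exceed $X(m)$. Its weight is $\mu^{-4}w(b)w(m)w(d)$.

*Lower bound on the weight of admissible triples.* Take $\alpha,\beta,\gamma$ independent. Then
$$\sigma=\sum_j\mathbb P\big(r\le G_j<L,\ (\alpha,\gamma_0^+)\in F,\ (\gamma_j^-,\beta)\in F\big).$$
On the $j$th event, let $m$ be the concatenation of $\gamma_1,\dots,\gamma_j$. Let $d$ be $\alpha$ stopped at its first level $\ge L$. Let $b$ be $\beta$ stopped at any level in $[L,3L)$.

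This triple is admissible; only self-avoidance needs checking. Place $\gamma$ so that $m$ runs from $(1,0)$ to a point $(s,y)$, where $s=G_j\le L-1$.

- The bridge $d$ starts at $(1,1)$ and lies in columns $\ge1$. In columns $\le s+1$ it is above $\gamma$.
- The bridge $b^*$ ends at $(s,y-1)$ and lies in columns $\le s$. In columns $\ge0$ it is below $\gamma$.

Thus $b^*,m,d$ are disjoint. The first turn consists of $(s+1,y-1)$ and $(s+1,y)$. These are on or below $\gamma$ because $s$ is a level, so they are not in $d$. Likewise, the vertices $(0,0)$ and $(0,1)$ of the second turn are on or above $\gamma$, so they are not in $b^*$. All other collisions are excluded by the columns occupied.

On the $j$th event, the first level of $\beta$ that is at least $L$ is less than $2L$, and the event involves no later piece of $\beta$. By the restart property, the conditional expected number of choices of $b$ is at least $U(L)$. Hence
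$$U(L)\sigma\le\sum_{\text{admissible}}w(b)w(m)w(d)=\mu^4\sum_{\text{admissible}}w\big(Z(b,m,d)\big). \tag{9}$$

*Upper bound.* The last sum is the expected number of admissible triples for which a strand $\Omega$, started in column $1$, begins with $Z(b,m,d)$. We bound this number for every fixed $\Omega$.

Such a triple is determined by $k=X(b)$. Indeed, $b^*$ is the part of $\Omega$ before its first visit to column $k+1$. The second turn consists of the two leftmost vertices visited after that time. This determines $m$. Finally, $d$ is the remainder of $\Omega$, stopped at its own first level $\ge L$.

Now suppose that $(b,m,d)$ and $(b',m',d')$ are two such triples, with $k=X(b)<k'=X(b')$. Up to its second turn, the first zigzag stays in columns $\le k+1\le k'$. That part of $\Omega$ is therefore contained in $b'^*$.

In particular, $b'^*$ travels back from column $k+1$ to column $k-X(m)$. All these columns belong to a single piece of $b'^*$, whose span exceeds $r$. The corresponding piece of $b'$ begins at a level at most $k'-k-1$. Condition 3 gives $k'-k>r'$.

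Since $k\in[L,3L)$, there are at most $2L/r'=2H$ triples. With (9), this proves (8).

### Step 3. An upper bound

Call $t\in\mathbb Z$ *good* if $\Phi(\gamma_t^-)\ge\lambda$ and $\Psi(\gamma_t^+)\ge\lambda$. By independence, this has probability $\pi_1\pi_2$.

Put $n_0=\lceil6u\rceil$ and $n=n_0\log_2K$. Since $\mathbb P(G_k<3r)$ decreases with $k$,
$$\mathbb P(G_{n_0}<3r)\le U(3r)/n_0\le\tfrac12.$$
Using independent blocks of $n_0$ pieces, we get $\mathbb P(G_n<3r)\le1/K$.

We divide the good indices $t$ into three types.

*Type I: $G_{t+n}-G_t<3r$.* This has probability at most $1/K\le u/U(L)$.

*Type II: $t$ is not of type I, and some good $t'$ satisfies $3r\le G_{t'}-G_t<L$.* Expand the product $\Psi(\gamma_t^+)\Phi(\gamma_{t'}^-)\ge\lambda^2$. Its terms are $g(\gamma_i^+)f(\gamma_j^-)$, where $0\le G_i-G_t<r$ and $0\le G_{t'}-G_j<r$. Hence
$$\sum_{i=t}^{t+n-1}\ \sum_{j:\ r\le G_j-G_i<L}g(\gamma_i^+)f(\gamma_j^-)\ge\lambda^2.$$
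The left side has mean $n\sigma$. So type II has probability at most $n\sigma/\lambda^2$.

*Type III: all other good indices.* Suppose that $t<t'$ are both of this type and $G_{t'}-G_t<L$. Then $G_{t'}-G_t<3r$, and so $t'<t+n$.

Set $t_0=0$, and let $t_{k+1}$ be the first index $t$ with $G_t\ge G_{t_k}+L$. The blocks $[t_k,t_{k+1})$ have i.i.d. lengths of mean $U(L)$, and each contains at most $n$ indices of type III. By the ergodic theorem and the law of large numbers, type III has probability at most $n/U(L)$.

Add the three bounds, and use (4), (8) and $n\le7u\log_2K$. This gives
$$\frac{ua}{1024A(r)}\le\frac{Cu\log K}{U(L)}\Big(1+\frac H{\lambda^2}\Big).$$
If $\lambda^2\ge H$, it follows that $U(L)a\le C(\log K)A(r)$. Otherwise,
$$U(L)a\le Kua=4K\lambda\le4K\sqrt H.$$
This proves (3), and hence Theorem 3. ∎

## 4. A polygon as two bridges

The leftmost column of a polygon $\Pi$ contains a vertical edge of $\Pi$, and so does the rightmost column. Delete the lowest such edge in each. What remains is a pair of disjoint bridges, the *arcs* $\Pi^+$ and $\Pi^-$. We place them to start at $(1,1)$ and $(1,0)$.

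Because the arcs are disjoint and have equal spans, $\Pi^+$ is above $\Pi^-$ and $\Pi^-$ is below $\Pi^+$. Their last vertices are vertically adjacent, so they have the same displacement. We call this displacement $V(\Pi)$, and call their common span the span of $\Pi$. Note that $w(\Pi)=w(\Pi^+)w(\Pi^-)$.

A *rung* is a unit square with one side in $\Pi^+$ and the opposite side in $\Pi^-$. Let $k(\Pi)$ be the number of rungs.

**Lemma 4.** Summing over the polygons of span less than $L$,
$$\sum_\Pi w(\Pi)(1+\mu^{-2})^{k(\Pi)/9}\le L^2.$$

*Proof.* For each $\Pi$, fix a family of at least $k(\Pi)/9$ vertex-disjoint rungs. For a subfamily $J$, reroute $\Pi^-$ along the other three sides of each rung in $J$.

The new vertices are distinct vertices of $\Pi^+$. So the result $\Pi^-_J$ is a bridge with the same span, of weight $\mu^{-2|J|}w(\Pi^-)$. The pair $(\Pi^+,\Pi_J^-)$ determines $\Pi^-$, by deleting the vertices of $\Pi^+$ from $\Pi_J^-$. It then determines $J$. The total weight of these pairs is therefore at most $U(L)^2\le L^2$. ∎

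Fix an integer $\ell\ge1$, a polygon $\Pi$ of span greater than $2\ell$, and $t\in\{0,\dots,\ell-1\}$. Let $s^\pm$ be the largest level of $\Pi^\pm$ that is at most $t$, and put $s=\min(s^+,s^-)$.

*Mark* the arc that attains this minimum, choosing $\Pi^+$ in case of a tie. Cut the marked arc at $s$, and cut the other arc at its first level $\ge s$. Both cuts are at levels at most $t$.

The two initial bridges, together with the mark, form the *left end* of $\Pi$ at $t$. Its weight is the product of their weights. The *right end* is defined in the same way from the mirror image of $\Pi$.

**Lemma 5.**

(a) For each choice of mark, the possible left ends have total weight at most $A(\ell)$.

(b) Given $\Pi$ and a left end, at most $\min(\ell,X(\xi))$ values of $t$ produce that end. Here $\xi$ is the piece of the marked arc that follows the cut.

(c) The left end is determined by $t$, the mark, and the edges of $\Pi$ that meet its first $\ell$ columns.

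*Proof.* (a) By symmetry, suppose that $\Pi^+$ is marked. The weight of an end is the probability that $\alpha$ and $\beta$ begin with its two bridges. For the ends whose upper bridge has $i$ pieces, these events are disjoint and are contained in $\{S_i<\ell\}\cap E_{S_i}$. Sum over $i$.

(b) Every such $t$ satisfies $s\le t<s+X(\xi)$.

(c) The given edges determine each arc up to its first visit to column $\ell+1$. Let $\mathcal L^\pm$ consist of $0$ and of those $j\in[1,t]$ for which this initial part of $\Pi^\pm$ crosses $x=j+\frac12$ exactly once.

Let $c^\pm$ be the least column visited by $\Pi^\pm$ from that first visit onwards. The levels of $\Pi^\pm$ in $[0,t]$ are exactly the elements of $\mathcal L^\pm$ that are less than $c^\pm$.

The given edges determine $c_0=\min(c^+,c^-)$. Indeed, $c_0$ is the least column $\le\ell$ containing a vertex outside the two initial parts, or $\ell+1$ if there is no such vertex.

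Since $s<c_0$, the level $s$ is the largest element less than $c_0$ in the set $\mathcal L^\pm$ of the marked arc. The other arc is cut at the smallest element $\ge s$ of its own set. ∎

## 5. Joining three polygons

In this section, distances are $\ell^1$ distances unless stated otherwise. We write $x_{\min}$ and $x_{\max}$ for the extreme columns of a placed polygon. The *increment* of a path is its last vertex minus its first.

### Three geometric lemmas

The first lemma is a variant of Madras's local joining procedure.

**Lemma 6.** Let $P,Q$ be polygons at distance $D\in\{10,11,12\}$, attained at $p\in P$ and $q\in Q$. They can be joined into one polygon by changes within distance $20$ of $p$, as follows. Each polygon is modified locally, one edge is deleted from each, and two disjoint connecting paths are added. There is a unit square with one side on each connecting path, and these two sides are opposite.

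*Proof.* By symmetry, assume that $p=(0,0)$ and $q=(a,b)$ with $a\ge b\ge0$. Then $a\ge5$. The points $(1,0)$ and $(2,\pm1)$ are closer to $q$ than $p$ is, so they are not in $P$. In particular, $P$ has an edge from $p$ to $(0,e)$ for some $e\in\{-1,1\}$.

- If $(1,e)\notin P$, replace this edge by the path $(0,0),(1,0),(1,e),(0,e)$.
- If $(1,e)\in P$, then it is joined to $(0,e)$, because its neighbours $(1,0)$ and $(2,e)$ are absent. Replace the middle vertex of $(0,0),(0,e),(1,e)$ by $(1,0)$.

In both cases the modified polygon has an edge $\{1\}\times I$, where $I\subset[-1,1]$ is a unit interval. In the same way, modify $Q$ so that it has an edge $\{a-1\}\times I'$, where $I'\subset[b-1,b+1]$.

Every point of the rectangle $[2,a-2]\times[-1,b+1]$ is at distance less than $D$ from both $p$ and $q$. So the rectangle meets neither polygon, before or after modification. Consider the union
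$$([1,2]\times I)\ \cup\ ([2,3]\times\operatorname{conv}(I\cup I'))\ \cup\ ([3,a-1]\times I').$$
Its boundary consists of the two chosen edges and two disjoint paths whose inner vertices lie in the rectangle. Delete the edges and add the paths. The required square is $[1,2]\times I$. ∎

**Lemma 7.** Let $\Gamma_1,\Gamma_2$ be lattice paths with linearly independent increments $d_1,d_2$. Then $\Gamma_1+z$ meets $\Gamma_2$ for at least $|\det(d_1,d_2)|$ vectors $z\in\mathbb Z^2$.

*Proof.* Extend both paths periodically to two-sided infinite walks. These stay within bounded distance of two nonparallel lines. So every lattice translate of the first walk meets the second, and they share a vertex. Hence the set of vectors in the statement meets every coset of $\mathbb Zd_1+\mathbb Zd_2$. ∎

**Lemma 8.** Let $P,R$ be placed polygons with
$$x_{\min}(R)\ge x_{\min}(P)+12,\qquad x_{\max}(R)\ge x_{\max}(P)+12.$$
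Suppose that some lattice translate of a polygon $Q$ meets both $P$ and $R$. Then some lattice translate of $Q$ has distance in $\{10,11,12\}$ from each of them.

*Proof.* Let $d_P(z)$ and $d_R(z)$ be the distances from $Q+z$ to $P$ and to $R$. The sets $\{d_P\le9\}$ and $\{d_R\le9\}$ are finite connected subsets of $\mathbb Z^2$, and they intersect.

Take the union of the squares $z+[-1,1]^2$ over $z$ in either set. Its outer boundary is a connected union of lattice edges. At every vertex of this boundary, $\min(d_P,d_R)\in\{10,11\}$.

At a leftmost boundary vertex, $Q+z$ lies to the left of $P$, so $d_R\ge12>d_P$. Similarly, $d_P\ge12>d_R$ at a rightmost one. The difference $d_P-d_R$ changes by at most $2$ along an edge. Hence $|d_P-d_R|\le1$ at some boundary vertex, and this vertex gives the required translate. ∎

### The construction

Fix an integer $\ell\ge100$, and consider the polygons with diameter in $[100\ell,101\ell]$. Call such a polygon *fat* if its width and height are both at least $8\ell$, and *thin* otherwise.

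Fix one of these two classes, and let $M$ be its weight. We define three subfamilies of the class.

- $\mathcal P$ consists of the polygons of width at least $100\ell$.
- $\mathcal R$ consists of those $R\in\mathcal P$ having a subpath $\Gamma_R$ that lies within distance $\ell$ of the left side of the bounding box and has increment $(\ell,y_1)$, with $y_1\ge0$.
- $\mathcal Q$ consists of the polygons $Q$ having a subpath $\Gamma_Q$ with increment $(x_2,\ell)$, where $x_2\le0$, subject to one further requirement. In the fat case, $\Gamma_Q$ must lie in $x\ge\frac12(x_{\min}(Q)+x_{\max}(Q))-\ell$. In the thin case, $Q$ must have height at least $100\ell$, and $\Gamma_Q$ must lie within distance $\ell$ of the top of the bounding box.

Every polygon in the class has an image in each subfamily under one of the eight symmetries of the square. For $\mathcal P$ this is clear. For $\mathcal R$, and for $\mathcal Q$ in the thin case, rotate suitably and follow the polygon from a leftmost (respectively, highest) vertex until it has moved $\ell$ inwards. A reflection then fixes the sign.

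For $\mathcal Q$ in the fat case, follow the polygon from any vertex until it first reaches sup-norm distance $\ell$ from that vertex. Rotate so that the vertical increment is $\pm\ell$. Reflect so that the starting vertex is in the right half of the bounding box. Reversing the subpath and reflecting in a horizontal line, as needed, then fixes the signs.

Consequently
$$\mathfrak m:=w(\mathcal P)w(\mathcal Q)w(\mathcal R)\ge(M/8)^3. \tag{10}$$

Fix the subpaths once and for all, and take $(P,Q,R)\in\mathcal P\times\mathcal Q\times\mathcal R$. Let $W$ be the width of $Q$. Place $P$ with a rightmost vertex at the origin. Place $Q$ with a leftmost vertex at the origin in the fat case, and with a lowest vertex at the origin in the thin case.

The increments of $\Gamma_R$ and $\Gamma_Q$ have determinant $\ell^2-x_2y_1\ge\ell^2$. By Lemma 7, there are at least $\ell^2$ translates $R'$ of $R$ whose copy of $\Gamma_R$ meets $\Gamma_Q$. Call each resulting triple $(P,Q,R')$ an *assembly*, and give it the weight $w(P)w(Q)w(R)$.

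Every assembly satisfies
$$W-60\ell\le x_{\min}(R')\le101\ell,\qquad\operatorname{dist}(P,R')\ge2\ell. \tag{11}$$
In the fat case, this holds because $W/2-2\ell\le x_{\min}(R')\le W$ and $8\ell\le W\le101\ell$. In the thin case, $W<8\ell$ and $|x_{\min}(R')|\le9\ell$, while $P$ lies in $y\le8\ell$ and $R'$ lies in $y\ge91\ell$.

We have $x_{\min}(P)\le-100\ell$, and (11) gives $x_{\max}(R')\ge W+40\ell$. So Lemma 8 applies. For each assembly, choose one translate $Q'$ of $Q$ whose distances from $P$ and from $R'$ lie in $\{10,11,12\}$. By (11), $Q'$ lies in the region
$$-60\ell-12\le x\le W+12. \tag{12}$$

Use Lemma 6 to join $P$ to $Q'$, and also $R'$ to $Q'$. Since $\operatorname{dist}(P,R')\ge200$, the two operations take place in disjoint regions, and neither region meets the third polygon. The result is a single polygon $\Pi$, of span less than $400\ell$.

The construction has four properties.

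**(J1)** The edges of $\Pi$ that meet its first $\ell$ columns are those of $P$. The edges that meet its last $\ell$ columns are those of $R'$. This follows from (11) and (12).

**(J2)** For fixed $(P,Q,R)$, different assemblies give different values of $V(\Pi)$. Indeed, by (J1), the arcs start at a fixed edge of $P$ and finish at the translate of a fixed edge of $R$.

**(J3)** The weight of an assembly is at most $Cw(\Pi)$, since boundedly many vertices were changed.

**(J4)** A polygon $\Pi$ arises from at most $Ck(\Pi)^2$ assemblies.

To check (J4), note that each arc runs from the $P$ part of $\Pi$ to the $R'$ part. So at each join, one connecting path belongs to $\Pi^+$ and the other to $\Pi^-$. Each join therefore contains a rung. Once these two rungs are specified, there are boundedly many possibilities for $P\cup Q'\cup R'$, and this union determines the assembly.

## 6. Proof of Theorem 1

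The assemblies have total weight at least $\ell^2\mathfrak m$. We now bound this weight from above.

Let $k_0=C_0\log\ell$, where $C_0$ is a large constant. By (J3), (J4) and Lemma 4, the assemblies with $k(\Pi)>k_0$ have total weight at most
$$C\ell^2\sup_{k>k_0}k^2(1+\mu^{-2})^{-k/9}\le\ell^{-2}. \tag{13}$$

For each remaining assembly, take the left end of $\Pi$ at $t$ and the right end at $t'$, and average over $t,t'\in\{0,\dots,\ell-1\}$. Fix one of the four possible pairs of marks. Below, $h$ and $h'$ range over left and right ends with these marks.

Let $\rho(h,h',v)$ be $\ell^{-2}$ times the total weight of the triples (assembly, $t$, $t'$) for which $k(\Pi)\le k_0$, the ends are $h$ and $h'$, and $V(\Pi)=v$. We bound $\rho$ in two ways.

**First bound.** Let $\nu(h,h')$ be $\ell^{-2}$ times the sum of $w(P)w(Q)w(R)$ over those $(P,Q,R,t,t')$ for which some assembly of $(P,Q,R)$ has ends $h,h'$ at $t,t'$.

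The marks are fixed. So (J1) and Lemma 5(c) show that each $(P,Q,R,t,t')$ contributes to at most one pair $(h,h')$. Together with (J2), this gives
$$\rho(h,h',v)\le\nu(h,h'),\qquad\sum_{h,h'}\nu(h,h')\le\mathfrak m. \tag{14}$$

**Second bound.** Removing the two ends from $\Pi$ leaves two nonempty middle bridges $\omega^+$ and $\omega^-$. Together with the ends, they determine $\Pi$. Their displacements are $v-v^+$ and $v-v^-$, where $v^\pm$ depend only on $h$ and $h'$.

For a piece $\xi$, put $\phi(\xi)=\min(1,X(\xi)/\ell)$. Define $\chi^\pm(\omega)$ as the product of the following factors, an empty product being $1$:

- $\phi$ of the first piece of $\omega$, if the arc $\pm$ is marked on the left;
- $\phi$ of the last piece of $\omega$, if the arc $\pm$ is marked on the right.

Given $\Pi$, Lemma 5(b) shows that the fraction of pairs $(t,t')$ producing $h,h'$ is at most $\chi^+(\omega^+)\chi^-(\omega^-)$. Set
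$$B^\pm(z)=\sum_{\substack{\omega:\ V(\omega)=z\\ 0<X(\omega)<400\ell}}w(\omega)\chi^\pm(\omega).$$
By (J3) and (J4),
$$\rho(h,h',v)\le Ck_0^2\,w(h)w(h')\,B^+(v-v^+)B^-(v-v^-). \tag{15}$$

Let $\bar\phi$ be the mean of $\phi$ under $w$, and let $\bar U=U(400\ell)$. By (1), $\bar\phi\,\bar U\le800$. The sum $\sum_zB^\pm(z)$ is at most:

- $\bar U$, if the arc has no mark;
- $\bar\phi\,\bar U$, if it has one mark;
- $\bar\phi+\bar\phi^2\bar U$, if it has both marks, where the first term accounts for bridges with a single piece.

There are two marks in total. So in every case
$$\Big(\sum_zB^+(z)\Big)\Big(\sum_zB^-(z)\Big)\le C. \tag{16}$$

**Conclusion.** Bound $\rho$ by the geometric mean of its bounds in (14) and (15). Sum over $v$, using Cauchy–Schwarz and (16). Then sum over $h,h'$, using Cauchy–Schwarz, (14) and Lemma 5(a). We obtain
$$\sum_{h,h',v}\rho(h,h',v)\le Ck_0\sum_{h,h'}\sqrt{\nu(h,h')\,w(h)w(h')}\le Ck_0A(\ell)\sqrt{\mathfrak m}.$$
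Summing over the four pairs of marks and adding (13) gives
$$\ell^2\mathfrak m\le\ell^{-2}+C(\log\ell)A(\ell)\sqrt{\mathfrak m}.$$
Since $A(\ell)\ge1$, it follows that $\ell^2\sqrt{\mathfrak m}\le C(\log\ell)A(\ell)$. By (10) and Theorem 3,
$$M\le C\big(A(\ell)\log\ell\big)^{2/3}\ell^{-4/3}\le C_\varepsilon\ell^{-4/3+\varepsilon}.$$

This holds for both the fat and the thin class. For large $L$, the interval $[L,2L]$ is covered by boundedly many intervals $[100\ell,101\ell]$. Summing over dyadic ranges proves the first assertion of Theorem 1.

A polygon of length at least $n$ has diameter at least $\sqrt n-1$. This gives the second assertion. ∎

## 7. Proof of Theorem 2

**(a)** By Theorem 1, the number of $n\in[N,2N]$ with $p_n\mu^{-n}>n^{-5/3+\delta}$ is at most
$$C_\varepsilon N^{-2/3+\varepsilon}(2N)^{5/3-\delta}=O(N^{1-\delta+\varepsilon}).$$
Sum over dyadic ranges.

**(b)** We use Kesten's method of switching patterns, as in [3]. *Pattern I* is the path from $(1,3)$ to $(2,3)$ that goes the long way round the boundary of $[0,3]^2$. *Pattern II* is obtained from it by replacing the edge from $(1,0)$ to $(2,0)$ with the detour through $(1,1)$ and $(2,1)$.

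A *slot* of a polygon is a lattice translate of $[0,3]^2$ such that the edges of the polygon contained in it form exactly one of these patterns. Switching the pattern in a slot gives another polygon with the same bounding box.

In a polygon of length greater than $16$, every occurrence of pattern I gives a slot. Indeed, the remaining vertices lie either all inside the box or all outside it, and the first case forces length at most $16$.

Pattern I can occur arbitrarily often in a self-avoiding walk. For such a pattern, Kesten's pattern theorem ([8]; [10, Theorem 7.2.3]) gives $c>0$ such that at most $Ce^{-cn}\mu^n$ self-avoiding walks of $n$ steps from the origin contain fewer than $cn$ occurrences. Deleting an edge turns a polygon into a walk. So, apart from a family of weight at most $Ce^{-cn}$, the polygons of length $n$ have at least $cn$ slots.

Place each polygon with the lower left corner of its bounding box at the origin. Sort the translates of $[0,3]^2$ into $16$ families, according to their position modulo $4$. The boxes in each family are vertex-disjoint. A polygon with at least $cn$ slots has at least $cn/16$ in some family.

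Fix a family. Call two polygons equivalent if they differ by switches in slots of that family. An equivalence class with $k$ such slots has $2^k$ members. Under the normalized weight on this class, the number of these slots containing pattern II is binomial, with parameters $k$ and $1/(1+\mu^2)$. Hence, for $k\ge1$, the members of any given length carry at most a fraction $Ck^{-1/2}$ of the weight of the class.

If a class contains a polygon of length $n$, then all its members have diameter at least $\sqrt n-1$. Sum over the classes with $k\ge cn/16$ and over the $16$ families. Theorem 1 gives
$$p_n\mu^{-n}\le Ce^{-cn}+Cn^{-1/2}\sum_{\operatorname{diam}\Pi\ge\sqrt n-1}w(\Pi)\le C_\varepsilon n^{-7/6+\varepsilon}.$$

**(c)** Let $c_n$ be the number of $n$-step self-avoiding walks from the origin. Submultiplicativity gives $c_n\ge\mu^n$. For odd $n\ge3$, the closing probability equals $2(n+1)p_{n+1}/c_n$. Apply (a) with $\delta/2$ and $\varepsilon/2$ in place of $\delta$ and $\varepsilon$. ∎
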